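\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{coro}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theo}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\EL}{\mathcal{EL}}
\newcommand{\MCG}{\mathcal{MCG}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\parskip=\medskipamount

\begin{document}
\title{Ending lamination spaces:\\ Dimension and connectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be an oriented surface of genus $g$ with $m$ punctures and
$\xi=3g-3+m\geq 2$. We show that the homotopy group in degree $\xi-1$ of the
ending lamination space $\EL(S)$ is non-trivial. If the virtual cohomological
dimension $v$ of the mapping class group exceeds $\xi$, then
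$\dim\EL(S)\leq v-2$. Either statement disproves a conjecture of Gabai.
We also show that $\dim\EL(S)=\xi-1$ if $g\leq 2$ or if $S$ is closed of
genus three.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For integers $0\leq k\leq n$ let $\R^n_k$ be the set of all points in $\R^n$
with at most $k$ rational coordinates. This space has covering dimension $k$,
and it is $(k-1)$-connected. The space $\R^{2k+1}_k$ is called the
\emph{N\"obeling space} of dimension $k$. It contains a copy of every separable
metric space of dimension at most $k$. Spaces of this kind are natural
candidates for Gromov boundaries of hyperbolic graphs which are not locally
finite.

Now consider an oriented surface $S$ of genus $g$ with $m$ punctures whose
\emph{complexity} $\xi=3g-3+m$ is at least two. Its curve graph $\CC(S)$ is
hyperbolic \cite{MM99}. Klarreich \cite{K99} (see also \cite{H06}) identified
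the Gromov boundary of $\CC(S)$ with the space $\EL(S)$ of \emph{ending
laminations}, i.e.\ of minimal geodesic laminations which fill $S$.

Hensel and Przytycki \cite{HP11} conjectured that $\EL(S)$ is the N\"obeling
space of dimension $\xi-1$, and they verified this for the five-punctured
sphere. Gabai \cite{G14} extended their theorem to all punctured spheres. For
arbitrary $S$ he proved that $\EL(S)$ is $(\xi-2)$-connected and locally
$(\xi-2)$-connected.

In higher genus, Gabai predicted a different answer. By the work of Harer
\cite{Ha86}, the virtual cohomological dimension of the mapping class group
$\MCG(S)$ equals
\[
v=\begin{cases} m-3 & \text{if } g=0,\\ 4g-5 & \text{if } m=0,\\
4g-4+m & \text{otherwise,}\end{cases}
\]
and the curve complex has the homotopy type of a wedge of spheres of dimension
$2\xi-v-1$. In the $(2\xi-1)$-sphere of projective measured laminations, this
dimension is Alexander dual to $v-1$. Gabai conjectured that $\EL(S)$ has
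dimension $v-1$ and is homeomorphic to $\R^{2\xi-1}_{v-1}$ (Section 19 of
\cite{G14}). The two conjectures disagree precisely if $v>\xi$, that is, if
$g\geq 3$ or if $g=2$ and $m\geq 1$.

We show that Gabai's conjecture is false for every one of these surfaces. The
first reason is that his connectivity theorem is optimal.

\begin{theorem}\label{thm1}
For every surface $S$ of complexity $\xi\geq 2$ the group
$\pi_{\xi-1}(\EL(S))$ is non-trivial. Moreover, $\EL(S)$ contains a compact
set of dimension at least $\xi-1$.
\end{theorem}

Thus the only N\"obeling space which can be homeomorphic to $\EL(S)$ is the
one proposed by Hensel and Przytycki. For $g\leq 1$, where Harer's spheres
have dimension $\xi-1$, the theorem goes back to \cite{G14}.

The second reason concerns the dimension. For $g\geq 1$, Gabai \cite{G14}
showed that $\dim\EL(S)\leq v$, and Bestvina and Bromberg \cite{BB19} obtained
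the same bound for the capacity dimension. Hamenst\"adt \cite{H25} and Durham,
Minsky and Sisto \cite{DMS25} constructed $\mathcal Z$-structures for the
mapping class group whose boundaries contain $\EL(S)$. By \cite{BM91,B96},
this lowers the bound to the conjectured value $v-1$. Our main result goes
below this value.

\begin{theorem}\label{thm2}
If $g\geq 3$, or if $g=2$ and $m\geq 1$, then $\dim\EL(S)\leq v-2$.
\end{theorem}

For a closed surface of genus $g\geq 3$ we conclude that
$3g-4\leq\dim\EL(S)\leq 4g-7$. In small genus the two theorems determine the
dimension.

\begin{coro}
If $g\leq 2$, or if $S$ is closed of genus three, then
$\dim\EL(S)=3g-4+m$.
\end{coro}

The new cases are the punctured surfaces of genus two and the closed surface of
genus three. For the remaining surfaces we do not determine the dimension, and
we do not prove the conjecture of Hensel and Przytycki.

The proof of Theorem \ref{thm2} starts from the combing of the mapping class
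group by splitting sequences of train tracks which was constructed by
Hamenst\"adt in \cite{H09}. Its lines fellow travel in the group, so they can
be used to fill cycles. They also follow geodesics in the curve graph, so the
fillings can be located in $\CC(S)$. This makes it possible to do homological
algebra in the group while measuring supports only in the curve graph. There
are three steps.

\begin{enumerate}
\item Show that $\dim\EL(S)\leq v-2$ if every cochain of top degree $v$ has a
primitive whose support is close to its own in the curve graph.
\item Reduce the existence of such primitives to a property of generators of
the dualizing module: they can be pushed to infinity in two different ways
without making progress in the curve graph.
\item Verify this property. For closed surfaces we push along fixed point sets
of orientation reversing involutions, and for punctured surfaces we push a
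puncture along a simple closed curve.
\end{enumerate}

The first step is carried out in Section 4. It adapts an argument of Bestvina
and Mess \cite{BM91} to a boundary which is not compact. The second step is
contained in Section 5, and the third occupies Sections 6 and 7. It depends on
the generator of the dualizing module found by Broaddus \cite{Br12}.

Theorem \ref{thm1} is proved in Section 3, independently of the later
sections. Section 2 collects the facts we use about laminations and train
tracks.

\section{Train tracks and the curve graph}

This section fixes notation and derives a filling lemma from the combing of
\cite{H09}. Chains and cochains have integer coefficients. Chains are finite,
whereas cochains may have infinite support. A \emph{curve} is the isotopy class
of an essential simple closed curve.

Equip $S$ with a complete hyperbolic metric of finite area. Every half-leaf of
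an ending lamination $\lambda$ is dense in $\lambda$, and the complementary
regions of $\lambda$ are ideal polygons and once punctured ideal polygons. Let
$M(\lambda)$ be the simplex of all transverse measures on $\lambda$ of length
one. If $\lambda_j\to\lambda$ in $\EL(S)$ and $\mu_j\in M(\lambda_j)$, then a
subsequence of the measured laminations $\mu_j$ converges to a point in
$M(\lambda)$ \cite{K99,H06}. We use the following results of Gabai
\cite{G14}.

\begin{theo}\label{gabai}
The separable metrizable space $\EL(S)$ is finite dimensional,
$(\xi-2)$-connected and locally $(\xi-2)$-connected.
\end{theo}

Let $\gamma_1,\dots,\gamma_\xi$ be a pants decomposition of $S$, and let
$\theta_i$ be the Dehn twist about $\gamma_i$. Write $n_i(\mu)$ for the
intersection number of a measured lamination $\mu$ with $\gamma_i$. Each
measured lamination is carried by one of the finitely many standard train
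tracks for the decomposition. The weights of the branches define the
\emph{Dehn--Thurston coordinates} (Sections 2.6--2.8 and 3.1 of \cite{PH92}).
On the set where all $n_i$ are positive, we obtain continuous twist functions
$t_1,\dots,t_\xi$ such that the following holds.
\begin{enumerate}
\item[(a)] The numbers $n_i(\mu),t_i(\mu)$ determine $\mu$.
\item[(b)] $t_i(\theta_j\mu)=t_i(\mu)+\delta_{ij}n_i(\mu)$.
\item[(c)] Each $t_i$ is linear on the cone of measures of a standard train
track. In particular, it is affine on $M(\lambda)$ for every
$\lambda\in\EL(S)$.
\end{enumerate}

Choose a torsion free subgroup $\Gamma<\MCG(S)$ of finite index. There is a
contractible simplicial complex $K$ of dimension $v$ on which $\Gamma$ acts
freely and cocompactly. For $m\geq 1$ one can take Harer's spine \cite{Ha86}.
For $m=0$ we have $v\geq 3$, and $\Gamma$ has a finite classifying space, so
Theorem VIII.7.1 of \cite{Bw82} applies. Fix a $\Gamma$-equivariant map $\pi$
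from the vertices of $K$ to the vertices of $\CC(S)$. Its image is coarsely
dense. The \emph{trace} $|c|\subset\CC(S)$ of a chain or cochain $c$ on $K$ is
the image under $\pi$ of the vertices of all simplices in the support of $c$.
We denote the $r$-neighborhood of a set $A\subset\CC(S)$ by $N_r(A)$.

The group $\MCG(S)$ acts properly and cocompactly on the graph whose vertices
are the complete train tracks and whose edges are the splits. Up to moving its
endpoints a bounded amount, any pair of vertices of this graph is joined by a
splitting sequence (Proposition 3.1 of \cite{H09}). These sequences can be
chosen and parametrized in such a way that they fellow travel (Theorem 6.4 of
\cite{H09}). The vertex cycles along a splitting sequence form a uniform
unparametrized quasi-geodesic in $\CC(S)$ \cite{MM04,H06}. An equivariant
quasi-isometry transfers these statements to $K$, with the following result.

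\begin{theo}\label{combing}
There is a number $L>0$, and for any two vertices $x,y$ of $K$ there is a
sequence of vertices $\rho_{x,y}(i)$ $(i\geq 0)$ which starts at $x$ and is
eventually equal to $y$, such that the following holds.
\begin{enumerate}
\item Consecutive terms are at distance at most $L$ in $K$, and
\[d(\rho_{x,y}(i),\rho_{x',y'}(i))\leq L(d(x,x')+d(y,y'))+L.\]
\item The points $\pi(\rho_{x,y}(i))$ lie in the $L$-neighborhood of a geodesic
from $\pi(x)$ to $\pi(y)$.
\end{enumerate}
\end{theo}

The bicombing by hierarchy paths of Durham, Minsky and Sisto \cite{DMS23} gives
a second proof of this theorem. The consequence we need is

\begin{lemma}\label{filling}
For every $r>0$ there is some $r'>0$ such that the following holds for every
geodesic segment $Q\subset\CC(S)$, possibly a point. A reduced cycle $z$ in $K$
with $|z|\subset N_r(Q)$ bounds a chain whose trace is contained in
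$N_{r'}(Q)$.
\end{lemma}
\begin{proof}
Let $P\supset K$ be the complex whose simplices are the sets of vertices of $K$
of diameter at most $3L+1$. The action of $\Gamma$ on $P$ is free and
cocompact. As $K$ is contractible, there is an equivariant chain map
$C_*(P)\to C_*(K)$ which is the identity on $C_*(K)$. It moves supports a
bounded distance.

Pick a vertex $x$ in the support of $z$ and put $f_i(y)=\rho_{x,y}(i)$. By the
first part of Theorem \ref{combing}, $f_i$ and $f_{i+1}$ are contiguous
simplicial maps $K\to P$. The map $f_0$ is constant, and $f_i(z)=z$ for large
$i$. Hence $z$ bounds a chain in $P$ whose vertices lie on combing lines
between vertices in the support of $z$. By the second part of Theorem
\ref{combing} and hyperbolicity of $\CC(S)$, these lines are mapped by $\pi$
into a neighborhood of $Q$ whose radius only depends on $r$. The image of this
chain in $C_*(K)$ is as required.
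\end{proof}

\section{Essential spheres}

In this section we prove Theorem \ref{thm1}. By a \emph{reflection} we mean an
orientation reversing involution of $S$ which has a fixed point. The following
observation is a form of the classical principle that such a symmetry forces
closed leaves.

\begin{lemma}\label{mirror}
No ending lamination is invariant under a reflection.
\end{lemma}
\begin{proof}
Choose the hyperbolic metric so that the reflection $r$ is an isometry. Its
fixed point set contains a simple geodesic $\alpha$ which is closed or has both
ends in cusps. Such a geodesic crosses every ending lamination $\lambda$.

Suppose that $r\lambda=\lambda$, and let $\ell$ be a leaf which crosses
$\alpha$. The leaves $\ell$ and $r\ell$ meet, so they coincide, and $\ell$ is
orthogonal to $\alpha$ at each crossing. Since half-leaves are dense, a lift of
$\ell$ to the universal covering crosses two distinct lifts of $\alpha$. It is
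preserved by the reflections in both of them. These reflections are lifts of
$r$, so their product is a non-trivial deck transformation. Then $\ell$ is
closed, which is impossible.
\end{proof}

Identify $\Z^\xi$ with the group generated by the Dehn twists
$\theta_1,\dots,\theta_\xi$.

\begin{proposition}\label{noflat}
There is no continuous $\Z^\xi$-equivariant map $\R^\xi\to\EL(S)$.
\end{proposition}
\begin{proof}
Glue hyperbolic pairs of pants according to the pants decomposition so that the
endpoints of their seams match. The reflections in the seams combine to a
reflection $r$ of $S$. It preserves each $\gamma_i$, and
$r\theta_ir=\theta_i^{-1}$. For a measured lamination $\mu$ which intersects
all $\gamma_i$ define $\tau(\mu)\in\R^\xi$ by
\[\tau_i(\mu)=\tfrac12\bigl(t_i(\mu)-t_i(r\mu)\bigr).\]
The functions $\tau_i$ have properties (b) and (c) of Section 2. Since
$n_i(r\mu)=n_i(\mu)$, property (a) shows that $\tau(\mu)=0$ only if
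$r\mu=\mu$. By Lemma \ref{mirror}, the compact convex set $\tau(M(\lambda))$
therefore misses the origin for every $\lambda\in\EL(S)$.

Assume that $f:\R^\xi\to\EL(S)$ is continuous and equivariant. For each $x$
there is a vector whose inner product with every point of $\tau(M(f(x)))$ is
positive. By the semicontinuity of $M$ stated in Section 2, the same vector
works in a neighborhood of $x$. A partition of unity produces a continuous map
$u:\R^\xi\to\R^\xi$ with
\begin{equation}\label{positive}
\langle u(x),\tau(\mu)\rangle>0\quad\text{for all }x\text{ and all }
\mu\in M(f(x)).
\end{equation}

The group $\Z^\xi$ acts cocompactly on the space of pairs $(x,\mu)$ with
$\mu\in M(f(x))$. The continuous functions $\tau_i(\mu)/n_i(\mu)-x_i$ on this
space are invariant and hence bounded. Thus for large $N$ we have
$\tau_i(\mu)>0$ if $x_i=N$, and $\tau_i(\mu)<0$ if $x_i=-N$.

Let $\Pi$ be the nearest point projection onto the cube $[-N,N]^\xi$. By
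Brouwer's theorem there is a point $x$ in the cube with $x=\Pi(x-u(x))$. Then
$u_i(x)=0$ if $|x_i|<N$, and $x_iu_i(x)\leq 0$ otherwise. It follows that
$\langle u(x),\tau(\mu)\rangle\leq 0$ for $\mu\in M(f(x))$, contradicting
(\ref{positive}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
If $\pi_{\xi-1}(\EL(S))$ were trivial, then $\EL(S)$ would be
$(\xi-1)$-connected by Theorem \ref{gabai}. We could then construct an
equivariant map $\R^\xi\to\EL(S)$ by induction over the skeleta of the standard
cubulation. This is excluded by Proposition \ref{noflat}.

Let $A$ be the image of an essential map $S^{\xi-1}\to\EL(S)$. By Theorem
\ref{gabai} and the Kuratowski--Dugundji theorem (Chapter V of \cite{Hu65}), a
map into $\EL(S)$ from a closed subset of a metric space of dimension at most
$\xi-1$ extends to the whole space. If $\dim A\leq\xi-2$, then the inclusion
of $A$ extends to the cone over $A$, and the sphere is not essential. Hence
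$\dim A\geq\xi-1$.
\end{proof}

\section{Cochains and dimension}

This section relates the dimension of $\EL(S)$ to the following property.

\begin{enumerate}
\item[$(P_k)$] There is a number $r>0$ such that every cocycle $c$ of degree
$k$ on $K$ is the coboundary of a cochain $b$ with $|b|\subset N_r(|c|)$.
\end{enumerate}

For $k>v$ this holds trivially, because $\dim K=v$.

\begin{proposition}\label{dimension}
We have $\dim\EL(S)\leq v-1$. If $(P_v)$ holds, then $\dim\EL(S)\leq v-2$.
\end{proposition}

We begin by describing the cohomology used in the proof. Write $Y=\EL(S)$. For
an open cover $\mathcal U$ of $Y$, call a set \emph{$\mathcal U$-small} if it
is contained in a member of $\mathcal U$. The finite $\mathcal U$-small sets
are the simplices of a simplicial complex. Those which lie in a closed set
$B\subset Y$ form a subcomplex. The direct limit over $\mathcal U$ of the
cohomology of these pairs is the \v Cech, or Alexander--Spanier, cohomology
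$H^*(Y,B)$.

Every class in $H^*(Y,B)$ is represented, for some $\mathcal U$, by a cocycle
$\phi$ on the $\mathcal U$-small simplices such that
\begin{equation}\label{nearB}
\phi(\sigma)=0\quad\text{if $\sigma$ lies in a member of $\mathcal U$ which
meets }B.
\end{equation}
Indeed, start with a relative cocycle on the nerve of a cover $\mathcal V$, and
let $\mathcal U$ be a star refinement of $\mathcal V$. Pull back by a map which
assigns to each point a member of $\mathcal V$ containing its
$\mathcal U$-star.

By Alexandroff's theorem, a separable metric space $Y$ of finite dimension
$d\geq 1$ has a closed subset $B$ with $H^d(Y,B)\neq 0$ (see \cite{W81}). In
view of Theorem \ref{gabai}, Proposition \ref{dimension} is therefore a
consequence of

\begin{lemma}\label{vanishing}
If $d\geq 1$ and $(P_{d+1})$ holds, then $H^d(Y,B)=0$ for every closed set
$B\subset Y$.
\end{lemma}
\begin{proof}
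Fix a vertex $x_0$ of $K$ and put $o=\pi(x_0)$. For each $\zeta\in Y$ choose a
ray $\gamma_\zeta$ in $\CC(S)$ from $o$ to $\zeta$ which is geodesic up to a
uniform additive error. For $y\in\CC(S)$ define the \emph{shadow}
\[\Sh_r(y)=\{\zeta\in Y\mid d(y,\gamma_\zeta)\leq r\}.\]
We use two standard consequences of hyperbolicity. First, there is some $a>0$
such that the diameter of $\Sh_r(y)$ in a visual metric is at most
$C(r)e^{-a\,d(o,y)}$. Second, for given $\zeta$ and $t$, the rays to all points
sufficiently close to $\zeta$ uniformly fellow travel $\gamma_\zeta$ up to time
$t$. The argument has three steps.

{\sl Step 1:} Transfer from $Y$ to $K$.

Let $t:Y\to\mathbb N$ be obtained by rounding up a continuous positive
function, and write $y_\zeta=\gamma_\zeta(t(\zeta))$. There is a number
$\kappa$ independent of $t$, and there is an open cover $\mathcal W$, such that
$d(y_\zeta,y_{\zeta'})\leq\kappa$ whenever $\{\zeta,\zeta'\}$ is
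$\mathcal W$-small.

We construct a chain map $F$ and a chain homotopy $J$ from the
$\mathcal W$-small simplices of dimension at most $d$ to $C_*(K)$. They satisfy
\begin{equation}\label{homotopy}
\partial J+J\partial=F-F_0,
\end{equation}
where $F_0$ is induced by the constant map to $x_0$. Moreover, there is a
number $r_1\geq\kappa$ independent of $t$ such that
\begin{equation}\label{traces}
|F\sigma|\subset N_{r_1}(y_\zeta),\qquad
|J\sigma|\subset N_{r_1}(\gamma_\zeta)
\quad\text{for every vertex $\zeta$ of }\sigma.
\end{equation}

Let $F(\zeta)$ be a vertex of $K$ whose image under $\pi$ is uniformly close to
$y_\zeta$. Inductively, let $F\sigma$ be a filling of $F\partial\sigma$ given
by Lemma \ref{filling} for $Q=\{y_\zeta\}$. Let $J\sigma$ be a filling of
$F\sigma-F_0\sigma-J\partial\sigma$ given by the same lemma for a geodesic $Q$
from $o$ to $y_\zeta$. The sets $Q$ for different vertices of $\sigma$ are at
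uniformly bounded Hausdorff distance. Hence the constants only depend on the
dimension of $\sigma$, and (\ref{traces}) follows.

{\sl Step 2:} Transfer from $K$ to $Y$.

Let $r_0$ be an upper bound for the diameter of the trace of a simplex of $K$,
let $r_2$ be the constant in $(P_{d+1})$, and put $R=r_0+r_1+r_2$. Represent a
class in $H^d(Y,B)$ by a cocycle $\phi$ and a cover $\mathcal U$ as in
(\ref{nearB}). The estimate for the diameter of shadows allows us to choose the
function $t$ in Step 1 so that $\Sh_{3R}(y_\zeta)$ is $\mathcal U$-small for
all $\zeta$. We may assume that $\mathcal W$ refines $\mathcal U$.

Call a vertex $x$ of $K$ \emph{deep} if $\Sh_R(\pi x)$ is not empty and
$\Sh_{2R}(\pi x)$ is $\mathcal U$-small. For such a vertex choose a point
$q(x)\in\Sh_R(\pi x)$. Call a simplex deep if all its vertices are deep. Note
that every vertex $x$ with $\pi x\in N_R(y_\zeta)$ for some $\zeta$ is deep.
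The image under $q$ of a deep simplex with vertex $x$ lies in
$\Sh_{2R}(\pi x)$ and hence is $\mathcal U$-small.

Define a cochain $\beta$ of degree $d$ on $K$ by $\beta(e)=\phi(qe)$ if $e$ is
deep, and $\beta(e)=0$ otherwise. It has the following properties.
\begin{enumerate}
\item[(i)] For $\zeta\in Y$, the cochain $\delta\beta$ vanishes on all
simplices with trace in $N_R(y_\zeta)$.
\item[(ii)] For $\zeta\in B$, both $\beta$ and $\delta\beta$ vanish on all
simplices with trace in $N_R(\gamma_\zeta)$.
\end{enumerate}
The first holds because these simplices are deep and $\phi$ is a cocycle. For
the second, let $e$ be a deep $d$-simplex with trace in $N_R(\gamma_\zeta)$ and
let $x$ be one of its vertices. The $\mathcal U$-small set $\Sh_{2R}(\pi x)$
contains both $qe$ and $\zeta$, so $\phi(qe)=0$ by (\ref{nearB}).

By $(P_{d+1})$ there is a cochain $b$ with $\delta b=\delta\beta$ and
$|b|\subset N_{r_2}(|\delta\beta|)$. Then $\omega=\beta-b$ is a cocycle on all
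of $K$. By (i), (\ref{traces}) and the choice of $R$, the cochain $b$ vanishes
on the support of each chain $F\sigma$. Therefore
\[\omega(F\sigma)=\phi(qF\sigma)\]
for every $\mathcal W$-small $d$-simplex $\sigma$. In the same way, (ii) shows
that $\omega(J\sigma)=0$ for every $\mathcal W$-small $(d-1)$-simplex $\sigma$
with a vertex in $B$. Since $F_0$ vanishes in degree $d\geq 1$, equation
(\ref{homotopy}) gives
\[\phi\circ qF=\omega\circ F=\delta(\omega\circ J).\]
Thus $\phi\circ qF$ represents the trivial class in $H^d(Y,B)$.

{\sl Step 3:} Comparison with the identity.

For a $\mathcal W$-small simplex $\sigma$ put
$D(\sigma)=\bigcup_{\zeta\in\sigma}\Sh_{2R}(y_\zeta)$. This set increases with
$\sigma$, and it contains the vertices of $\sigma$ and of $qF\sigma$. As
$\kappa\leq R$, it lies in $\Sh_{3R}(y_\zeta)$ for any $\zeta\in\sigma$, so it
is $\mathcal U$-small. The complex of all finite subsets of $D(\sigma)$ is
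acyclic. By the acyclic carrier theorem, there is a chain homotopy $H$ between
the inclusion and $qF$ such that $H\sigma$ has its vertices in $D(\sigma)$.
Hence
\[\phi-\phi\circ qF=\delta(\phi\circ H).\]
By (\ref{nearB}), the cochain $\phi\circ H$ vanishes on simplices with a vertex
in $B$. Together with Step 2, this shows that the class of $\phi$ is trivial.
\end{proof}

\section{Escaping planes}

Our next task is to give a geometric criterion for $(P_v)$. Let $\T(S)$ be the
Teichm\"uller space of $S$ with the Teichm\"uller metric. It is an open ball of
dimension $2\xi$. A \emph{thick part} of $\T(S)$ is the set of all surfaces
without closed geodesics shorter than a given number $\epsilon>0$. The mapping
class group acts cocompactly on each thick part, and every invariant cocompact
set is contained in a thick part.

Fix an equivariant map $K\to\T(S)$. The \emph{dualizing module}, or Steinberg
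module, is the cohomology group with compact support
\[\St(S)=H^v_c(K)=H^v(\Gamma;\Z\Gamma).\]
It does not change if $K$ is replaced by another contractible complex on which
a finite index subgroup of $\MCG(S)$ acts freely and cocompactly.

Put $w=2\xi-v$. A \emph{plane} is a closed subset $W\subset\T(S)$ which is
homeomorphic to $\R^w$, is oriented, and meets each thick part in a compact
set. Its Poincar\'e dual is a class in $H^v(\T(S),\T(S)-W)$. The pull-back of
this class to $K$ has compact support and defines an element $[W]\in\St(S)$.
This element does not depend on the choices made, since equivariant homotopies
take place in a thick part.

A \emph{wing} of $W$ is a closed subset of $\T(S)$ which is homeomorphic to
$\R^w\times[0,\infty)$ and has boundary $W$. We say that $W$ \emph{escapes} if
it has two wings $Z^+,Z^-$ such that the following holds for each thick part
$X$.
\begin{enumerate}
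\item[(E1)] There is a finite set of curves such that at every point of
$(Z^+\cup Z^-)\cap X$ one of them has uniformly bounded length.
\item[(E2)] For every $R>0$, the set of points in $Z^+\cap X$ at distance at
most $R$ from $Z^-\cap X$ is bounded.
\end{enumerate}

\begin{proposition}\label{criterion}
If $\St(S)$ is generated as an abelian group by classes of escaping planes,
then $(P_v)$ holds.
\end{proposition}
\begin{proof}
Let $W$ be an escaping plane with wings $Z^\pm$. For a closed set
$A\subset\T(S)$ let $K_A$ be the subcomplex of all simplices of $K$ whose
images miss $A$. The dual of $W$ defines a class in $H^v(K,K_W)$. We represent
it by a cochain $\omega$, which has finite support. The fundamental class of
$W$ vanishes in the Borel--Moore homology of a wing, so $\omega$ is trivial in
$H^v(K,K_{Z^\pm})$. Thus
\[\omega=\delta b^+=\delta b^-\]
for cochains $b^\pm$ supported on simplices whose images meet $Z^\pm$.

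If $x$ is a vertex of a simplex $e$, then the curve $\pi(x)$ has uniformly
bounded length on the image of $e$. Two curves of bounded length on the same
surface are at bounded distance in $\CC(S)$. So by (E1), the traces $|b^\pm|$
are bounded.

Fix a vertex $x_0$ of $K$. For $h\in\Gamma$ let $b_h$ be that one of the two
cochains $hb^+,hb^-$ whose support is farther from $x_0$ in $K$, with an
arbitrary choice in case of a tie. We claim that the supports of the cochains
$b_h$ form a locally finite family. Indeed, if the support of $b_h$ meets the
ball of radius $R$ about $x_0$, then $h^{-1}x_0$ is within distance $R$ of the
supports of both $b^+$ and $b^-$. By (E2) and properness of the action on
$\T(S)$, this happens for only finitely many $h$.

Since $K$ has dimension $v$, every cochain of degree $v$ is a cocycle. Let $e$
range over representatives of the finitely many orbits of $v$-simplices, and
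let $e^*$ be the cochain dual to $e$. By assumption there are finitely many
escaping planes, with associated cochains $\omega_1,\dots,\omega_s$, such that
\[e^*=\sum_i k_{e,i}\,\omega_i+\delta a_e,\]
where $k_{e,i}\in\Z$ and $a_e$ has finite support. Let $b_{i,h}$ be the
primitive of $h\omega_i$ chosen above. For an arbitrary cochain $c$ of degree
$v$ put
\[b=\sum_e\sum_{h\in\Gamma}c(he)\Bigl(ha_e+\sum_ik_{e,i}\,b_{i,h}\Bigr).\]
This sum is locally finite, and $\delta b=c$. The trace of the cochain in
parentheses lies in a uniformly bounded neighborhood of $|he|$. This proves
$(P_v)$.
\end{proof}

{\bf Remark:} One wing suffices to find controlled primitives of cochains with
finite support. The second wing makes the infinite sum meaningful. Infinite
sums are needed because $\EL(S)$ is not compact.

\section{Closed surfaces}

Throughout this section $S$ is closed of genus $g\geq 2$, so that $w=2g-1$. We
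show

\begin{proposition}\label{closed}
There is a plane $W\subset\T(S)$ whose class generates $\St(S)$ as a module
over $\MCG(S)$. If $g\geq 3$, then $W$ escapes.
\end{proposition}

We first recall the description of $\St(S)$ in terms of the curve complex
$\widehat\CC(S)$, the flag complex with one-skeleton $\CC(S)$
\cite{Ha86,I02}. For small $\epsilon$, the thick part $X$ defined by $\epsilon$
is a contractible manifold with corners. Let $\ell_c$ be the length function of
a curve $c$. The map
\[\nu:\T(S)-X\to\widehat\CC(S)\]
with barycentric coordinates proportional to $\max\{\epsilon-\ell_c,0\}$ is a
homotopy equivalence. Duality yields equivariant isomorphisms
\begin{equation}\label{harer}
\St(S)=H^v_c(X)\cong H_w(\T(S),\T(S)-X)\cong H_{w-1}(\widehat\CC(S)).
\end{equation}
The class of a plane $W$ corresponds, up to sign, to the image under $\nu$ of a
sphere in $W$ which surrounds $W\cap X$.

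Let $c_1,\dots,c_{2g}$ be a \emph{chain} of curves. This means that consecutive
curves intersect once and all other pairs are disjoint. Let $\Delta$ be the
simplex with vertex set $\{1,\dots,2g\}$. For a proper face $I$ of $\Delta$,
let $S_I$ be a regular neighborhood of $\bigcup_{i\in I}c_i$. The curves which
can be isotoped into $S_I$ span a subcomplex $\widehat\CC_I$ of
$\widehat\CC(S)$. It is a cone with apex any boundary curve of $S_I$. Hence up
to homotopy there is a unique map
\[\psi:\partial\Delta\to\widehat\CC(S)\]
which sends each face $I$ into $\widehat\CC_I$. The following is Theorem 4.2 of
\cite{Br12}; see also \cite{BBM15}.

\begin{theo}[Broaddus]\label{broaddus}
The class of $\psi$ generates $H_{2g-2}(\widehat\CC(S))$ as a module over
$\MCG(S)$.
\end{theo}

{\bf Remark:} Broaddus represents the chain by loops through a common base
point, and he uses regular neighborhoods of unions of these loops. With their
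complementary discs filled in, these are proper subsurfaces which contain $S_I$
up to isotopy. They define contractible carriers for both his map and $\psi$,
so the two maps are homotopic.

Now let $P$ be a right angled hyperbolic polygon with sides
$s_0,\dots,s_{2g+1}$. Double $P$ along the even sides to obtain a sphere with
$g+1$ holes, and double this surface along its boundary. We identify the result
with $S$. It carries commuting reflections $r^+,r^-$ with quotient $P$. The
preimage of $s_i$ is a simple closed curve $c_i$, and $c_1,\dots,c_{2g}$ is a
chain. The fixed point set of $r^+$ consists of the curves $c_i$ with $i$ odd,
and that of $r^-$ consists of those with $i$ even.

Let $R^\pm\subset\T(S)$ be the fixed point set of $r^\pm$, and define
\[W=R^+\cap R^-.\]
Thus $W$ is the space of marked right angled polygons with $2g+2$ sides.

\begin{lemma}\label{wings}
The set $W$ is a plane. If $g\geq 3$, then it escapes.
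\end{lemma}
\begin{proof}
The closed set $R^+$ is the space of marked hyperbolic structures with geodesic
boundary on the holed sphere $S/r^+$. This surface is cut into hexagons by
$3g-3$ arcs: the $g+1$ even sides, a system of $g-2$ arcs joining odd sides in
one copy of $P$, and their mirror images in the other copy. A right angled
hexagon is determined by the lengths of three alternate sides, and these can be
prescribed freely. So the logarithms of the lengths of the orthogeodesic
representatives of the arcs identify $R^+$ with $\R^{3g-3}$.

In these coordinates $r^-$ exchanges $g-2$ pairs of coordinates. Therefore $W$
is a linear subspace of dimension $2g-1$. If $g\geq 3$, it is a proper subspace
and hence has a wing $Z^+\subset R^+$. By symmetry it also has a wing
$Z^-\subset R^-$.

Let $X$ be any thick part. Up to the action of the mapping class group, the
pairs consisting of a surface in $X$ and an isometric reflection form a compact
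set. Hence the length of the fixed point set of the reflection is bounded. This
means that the odd curves $c_i$ have bounded length on $R^+\cap X$, and the
even ones have bounded length on $R^-\cap X$. We obtain (E1).

At a point of $R^+\cap X$ within a given distance of $R^-\cap X$, all the curves
$c_i$ have bounded length. As these curves fill $S$, such points form a bounded
set. This gives (E2). For every $g\geq 2$ it also shows that $W\cap X$ is
compact.
\end{proof}

\begin{lemma}\label{identify}
Under the isomorphism {\rm(\ref{harer})}, the class $[W]$ corresponds up to
sign to the class of $\psi$.
\end{lemma}
\begin{proof}
By an \emph{interval} we mean a proper subset of $\{1,\dots,2g\}$ of the form
$I=\{i,\dots,j\}$. Intervals correspond bijectively to pairs
$s_{i-1},s_{j+1}$ of non-adjacent sides of $P$. The common perpendicular of
such a pair may be a side of $P$. Its preimage in $S$ is the multi-curve $m_I$
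which consists of the boundary curves of $S_I$. On $W$, the components of $m_I$
have the same length, which we denote by $\ell_I$.

Call two intervals \emph{compatible} if they are nested or if their union is
not a set of consecutive integers. This holds if and only if the perpendiculars
do not cross. Let $\Sigma$ be the simplicial complex of all families of
pairwise compatible intervals. A point of $\partial\Delta$, viewed as a
non-negative function on $\{1,\dots,2g\}$, is a positive combination of the
characteristic functions of a unique such family. The family consists of the
maximal intervals in the superlevel sets of the function. Thus $\Sigma$ is a
subdivision of $\partial\Delta$, with the vertex $I$ at the barycenter of the
face $I$.

Map the vertex $I$ of $\Sigma$ to the barycenter of the simplex $m_I$ and
extend linearly. A face $J$ of $\partial\Delta$ is subdivided by intervals
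contained in $J$, so it is mapped into $\widehat\CC_J$. We may therefore take
this map to be $\psi$.

Let $X$ be the thick part used in (\ref{harer}). At a point of $W-X$, the
geodesics shorter than $\epsilon$ form an embedded multi-curve which is
invariant under $r^+$ and $r^-$. None of its components crosses one of its
mirror images. So each component either is one of the curves $c_i$, or it
avoids their intersection points and meets them orthogonally. Consequently the
multi-curve is the union of the $m_I$ over a compatible family. This shows that
the restriction of $\nu$ to $W-X$ equals $\psi\circ\nu_0$, where
$\nu_0:W-X\to\Sigma$ has barycentric coordinates proportional to
\[k_I\max\{\epsilon-\ell_I,0\}\]
and $k_I\in\{1,2\}$ is the number of components of $m_I$.

It remains to see that $\nu_0$ has degree $\pm1$ on a sphere surrounding
$W\cap X$. Choose a maximal simplex of $\Sigma$. The corresponding $2g-1$
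perpendiculars cut $P$ into right angled hexagons and pentagons. Their lengths
can be prescribed freely and determine $P$. Thus the functions $\ell_I$ for the
vertices $I$ of the simplex identify $W$ with $(0,\infty)^{2g-1}$. The preimage
under $\nu_0$ of the open simplex is the cube $(0,\epsilon)^{2g-1}$. On this
cube, $\nu_0$ is a radial projection from the point
$(\epsilon,\dots,\epsilon)\in W\cap X$. Each of its fibers is a ray from this
point which leaves every compact subset of $W$. Such a ray has intersection
number $\pm1$ with the sphere, and the lemma is proved.
\end{proof}

Proposition \ref{closed} now follows from Theorem \ref{broaddus} and Lemmas
\ref{wings} and \ref{identify}.

{\bf Remark:} For $g=2$ we have $W=R^+=R^-$, and the construction produces no
wing. This is as it should be, since in this case $\dim\EL(S)=2=v-1$.

\section{Adding punctures}

In this final section we treat punctured surfaces and complete the proof of
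Theorem \ref{thm2}. Let $S$ have genus $g\geq 2$, and let $S'$ be obtained from
$S$ by removing one more point.

\begin{proposition}\label{puncture}
Assume that $\St(S)$ is generated by classes of planes, and by classes of
escaping planes if $S$ has punctures. Then $\St(S')$ is generated by classes of
escaping planes.
\end{proposition}

We use the Bers fibration $\T(S')\to\T(S)$ \cite{Be73}. It does not increase
distances. Its fiber over $y$ is the universal covering of the hyperbolic
surface $y$, and we write its points as pairs $(y,z)$. The fibration is
equivariant for the mapping classes which fix the new puncture. The kernel
$\pi_1(S)$ of the Birman exact sequence acts on the fibers by deck
transformations. By cocompactness, a thick part of $\T(S')$ projects into a
thick part of $\T(S)$, and on it the point $z$ stays at bounded depth in the
cusps.

Let $c$ be a curve on $S$. The lifts of its geodesic representative divide the
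fiber over $y$ into regions. These regions correspond to the vertices of a tree
which does not depend on $y$. For such a vertex $\Omega$ denote the region by
$\Omega(y)$. The set of pairs $(y,z)$ with $z\in\Omega(y)$ is connected, and on
this set the geodesic $c$ misses the new puncture. It therefore defines a fixed
curve $c_\Omega$ on $S'$ (compare \cite{KLS09}).

\begin{lemma}\label{lift}
For every thick part $X'\subset\T(S')$ and every $L>0$ there is a number $L'>0$
such that the following holds. If $(y,z)\in X'$, if $\ell_c(y)\leq L$ and if
$z$ lies in the closure of $\Omega(y)$, then the length of $c_\Omega$ at
$(y,z)$ is at most $L'$.
\end{lemma}
\begin{proof}
By equivariance we may assume that $(y,z)$ lies in a fixed compact set. Then
only finitely many pairs $(c,\Omega)$ satisfy the assumptions.
\end{proof}

\begin{proof}[Proof of Proposition \ref{puncture}]
We may assume that $\Gamma$ fixes the punctures of $S$. Pull back the Bers
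fibration by the map $K\to\T(S)$. If $S$ has punctures, remove from each fiber
the open horoballs which cover the cusp neighborhoods of area one. The result
is a fiber bundle $K'\to K$ with contractible total space. The preimage of
$\Gamma$ under the Birman homomorphism acts on $K'$ freely and cocompactly.

Since $K$ is contractible, the bundle is trivial. The compactly supported
cohomology of its fiber $\Phi$ is free abelian and concentrated in one degree
$j$. By the K\"unneth formula,
\begin{equation}\label{kuenneth}
\St(S')\cong\St(S)\otimes H^j_c(\Phi).
\end{equation}
If $S$ is closed, then $j=2$, and $H^2_c(\Phi)$ is generated by the dual of a
point. Otherwise $j=1$, and $\Phi$ is properly homotopy equivalent to the tree
dual to the lift of an ideal triangulation. In this case $H^1_c(\Phi)$ is
generated by the duals of the lifts of the edges of the triangulation.

Let $\alpha$ be a lift of a simple closed geodesic or of a simple geodesic with
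both ends in cusps. It determines a geodesic $\alpha(y)$ in the fiber over each
point $y$. The union of these geodesics is a closed subset of $\T(S')$. Using
arc length from a continuous section, we identify it with $\T(S)\times\R$.

The dual of the section $\T(S)\times\{0\}$ has compact support in each fiber of
$K'$. If $\alpha$ ends in cusps, the same is true for the dual of
$\T(S)\times\R$. For a plane $W\subset\T(S)$, the dual of $W\times\{0\}$ or of
$W\times\R$ is the cup product of this class with the pull-back of the dual of
$W$. Under (\ref{kuenneth}) it corresponds, up to sign, to the tensor product
of $[W]$ with the dual of a point or of $\alpha$, respectively. We now treat
the two cases separately.

{\sl Case 1:} $S$ is closed.

Let $\alpha$ be a lift of a simple closed geodesic $c$, and let $W$ be any
plane in $\T(S)$. Then $W\times\{0\}$ is a plane in $\T(S')$. By
(\ref{kuenneth}), the classes of these planes generate $\St(S')$. We claim that
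$W\times\{0\}$ escapes, with wings
\[Z^+=W\times[0,\infty),\qquad Z^-=W\times(-\infty,0].\]

Let $X'$ be a thick part of $\T(S')$. If $(y,z)\in(Z^+\cup Z^-)\cap X'$, then
$y$ lies in a fixed compact subset of $W$, so $\ell_c(y)$ is bounded. Moreover,
$z$ lies in the closure of $\Omega(y)$ for a fixed region $\Omega$ adjacent to
$\alpha$. Lemma \ref{lift} gives (E1).

Let $h\in\pi_1(S)$ translate $\alpha$ in the positive direction, and fix a
point $x\in\T(S')$. The set $Z^\pm\cap X'$ lies in a bounded neighborhood of
$\{h^{\pm i}x\mid i\geq 0\}$. By properness, the distance
$d(h^ix,h^{-k}x)=d(h^{i+k}x,x)$ tends to infinity with $i+k$. This gives (E2).

{\sl Case 2:} $S$ has punctures.

Let $\alpha$ be a lift of an edge of an ideal triangulation, and let $W$ be an
escaping plane in $\T(S)$ with wings $Z^\pm$. Both ends of $\alpha$ go out into
cusps. So over a compact subset of $\T(S)$, the set $\T(S)\times\R$ meets a
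thick part $X'\subset\T(S')$ in a compact set. In particular, $W\times\R$ is a
plane. By (\ref{kuenneth}), the classes of these planes generate $\St(S')$. We
claim that $W\times\R$ escapes, with wings $Z^\pm\times\R$.

Property (E2) follows from the same property for $Z^\pm$, from the compactness
just noted, and from the fact that the projection does not increase distances.

To check (E1), let $(y,z)\in X'$ lie on one of the wings. By (E1) for $W$, some
curve $c$ from a fixed finite set has bounded length at $y$. The geodesic
$\alpha$ crosses only finitely many lifts of $c$, and these do not depend on
$y$. So $z$ lies in the closure of $\Omega(y)$ for a region $\Omega$ from a
fixed finite set. By Lemma \ref{lift}, the finitely many curves $c_\Omega$ have
the required property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2} and of the Corollary]
The image of an escaping plane under a mapping class escapes. Hence by
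Proposition \ref{closed}, the group $\St(S)$ is generated by classes of planes
if $S$ is closed of genus $g\geq 2$, and by classes of escaping planes if
$g\geq 3$. Proposition \ref{puncture} and induction on $m$ show that it is also
generated by classes of escaping planes if $g\geq 2$ and $m\geq 1$. Thus for
all surfaces in Theorem \ref{thm2}, Proposition \ref{criterion} yields $(P_v)$,
and Proposition \ref{dimension} yields $\dim\EL(S)\leq v-2$.

If $g\leq 1$, or if $S$ is closed of genus two, then $v=\xi$. The first part of
Proposition \ref{dimension} then gives $\dim\EL(S)\leq\xi-1$. If $g=2$ and
$m\geq 1$, or if $S$ is closed of genus three, then $v=\xi+1$, and Theorem
\ref{thm2} gives the same bound. The reverse inequality is contained in Theorem
\ref{thm1}.
\end{proof}

\end{document}
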